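\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{corr}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{{\rm Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Prescribing resonances]{Prescribing resonances on convex co-compact hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $\delta\leq 1/2$, we prove that the resonances of a convex co-compact hyperbolic surface with limit set of dimension $\delta$ can be chosen freely, together with their Jordan blocks, in any compact part of the strip $0<\Re s<\delta$. This fails in $\Re s<0$, where we find a region containing the negative real axis in which no non-elementary surface has a resonance.
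\end{abstract}

\section{Introduction}

By a theorem of Colin de Verdi\`ere \cite{CdV}, any finite list of positive numbers is the beginning of the non-zero spectrum of a metric on a given closed manifold of dimension at least three. For Schr\"odinger operators on the half-line, Korotyaev \cite{Ko} showed that the resonances in a bounded region are free parameters. In both cases there is an infinite dimensional space of operators to choose from. A convex co-compact hyperbolic surface has only finitely many moduli, and its resonances are zeros of an Euler product, the Selberg zeta function \cite{PaPe,BJP}. It is thus natural to ask which finite configurations of resonances occur in constant curvature $-1$. The purpose of this paper is to answer this question in the strip $0<\Re s<1/2$, and to show that the answer changes as soon as one leaves the strip.

Let us first recall the definitions. Let $M=\Gamma\backslash\hh^2$ be an oriented convex co-compact hyperbolic surface of infinite area, and let $\delta_\Gamma$ be the Hausdorff dimension of the limit set $\Lambda_\Gamma$. The resolvent $(\Delta_M-s(1-s))^{-1}$ continues meromorphically to $\cc$ by \cite{MaMe,GuZw}, and its poles are the \emph{resonances} of $M$. At a resonance $s_0\neq 1/2$ the residue has finite rank, and $\Delta_M-s_0(1-s_0)$ is nilpotent on its range. We call the list
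\[
\mathbf m=(m_1\geq m_2\geq\dots)
\]
of the sizes of the Jordan blocks of this nilpotent operator the \emph{Jordan type} of $s_0$. The multiplicity of $s_0$ is $\sum m_i$ and the order of the pole is $m_1$. The \emph{Ruelle resonances} are the poles of the resolvent $(-X-\lambda)^{-1}$ of the geodesic vector field $X$, continued as in \cite{DyGu}, and their Jordan types are defined in the same way.

The resonances lie in $\Re s\leq\delta_\Gamma$, those with $\Re s\geq 1/2$ are real, and complex conjugation preserves resonances and their Jordan types; see \cite{Bo}. Our first result says that, locally in the strip, there is no further constraint.

\begin{theo}\label{main}
Let $\delta\in(0,1/2]$ and let $K$ be a compact subset of $\{0<\Re s<\delta\}$. Let $Z\subset K$ be a finite set, possibly empty, which is invariant under complex conjugation. For each $w\in Z$ let $\mathbf m(w)$ be a non-empty finite non-increasing list of positive integers, with $\mathbf m(\bar w)=\mathbf m(w)$. Then there is a non-elementary convex co-compact hyperbolic surface $M=\Gamma\backslash\hh^2$ with $\delta_\Gamma=\delta$ such that\\
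1) the resonances of $M$ in $K$ are exactly the points $w\in Z$, and $w$ has Jordan type $\mathbf m(w)$;\\
2) the Ruelle resonances of $M$ in $K-1$ are exactly the points $w-1$ with $w\in Z$, and $w-1$ has Jordan type $\mathbf m(w)$.
\end{theo}

With $\delta=1/2$ this covers every compact subset of $0<\Re s<1/2$. The topology of $M$ depends on the data. The theorem produces poles of arbitrarily high order, for the Laplacian and for the geodesic flow, at any point of the strip, real or not. We know of no earlier example of a pole of order two on a non-elementary surface. The hyperbolic cylinder has double poles \cite[Chapter 5]{Bo}, and Autin \cite{Au} obtained higher order poles on $\hh^2$ by adding a complex potential. On closed hyperbolic surfaces the Jordan blocks of $X$ have size at most two \cite[Section 3]{GHW}.

Earlier constructions control resonances in a different way. Finite covers create many resonances near $\delta_\Gamma$ \cite{JNS}, while random covers create none in compact subsets of $\Re s>\delta_\Gamma/2$ \cite{CMN}. When all closed geodesics become long, the rescaled resonances near $0$ approach the zeros of the zeta function of a graph \cite{We,LMPT}. None of these results fixes the position of a resonance other than $\delta_\Gamma$. For eigenvalues of closed manifolds of constant curvature, an approximate prescription theorem in which the curvature is rescaled was recently proved in \cite{Mu}. Theorem \ref{main} also shows that in the conjecture of Jakobson--Naud \cite{JaNa}, which allows finitely many resonances in $\Re s>\delta_\Gamma/2+\eps$, these exceptions cannot be restricted in number or position by $\delta_\Gamma\le 1/2$ alone.

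Our second result shows that the strip cannot be widened to the left.

\begin{theo}\label{lens}
A non-elementary convex co-compact hyperbolic surface has no resonance in
\[
\{\Re s<0,\ |\cos\pi s|\leq1\}=\{\Re s<0,\ \sinh(\pi|\Im s|)\leq|\sin(\pi\Re s)|\}.
\]
\end{theo}

This was known at the negative integers \cite{BuOl,GHW} and at the negative half-integers \cite{GHW}. We do not determine which of the remaining points of $\Re s<0$ occur as resonances. Since $0$ is always a resonance \cite{GHW,APW}, and since $\delta_\Gamma$ is a resonance and takes every value in $(0,1)$, we obtain

\begin{corr}
The real numbers which are resonances of some non-elementary convex co-compact hyperbolic surface are exactly those of $[0,1)$.
\end{corr}

Let us describe the proofs briefly. Both use the correspondence of Guillarmou--Hilgert--Weich \cite{GHW} between generalized resonant states and conformal distributions supported on the limit set. For Theorem \ref{main}, we take a Schottky group with one generator $h$ of small translation length $\ell$, the other generators having very small isometric circles. We sum over the powers of $h$, as Mayer \cite{Ma} does for a parabolic element. When $0<\Re s<1/2$, this sum is a constant of size $\ell^{2s-1}$ up to a bounded error. The large constant dominates the equation for conformal distributions, which reduces to a finite symmetric matrix close to
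\[
\sum_e J_e\,e^{-s\tau_e}.
\]
Here the real numbers $\tau_e$ encode the radii and the matrices $J_e$ encode a finite cover. Such sums are flexible enough to approximate any symmetric matrix function we need. We then remove the error by Brouwer's fixed point theorem, in the spirit of the stability arguments of \cite{CdV}. For Theorem \ref{lens}, we write the condition that a distribution vanishes on one gap of the limit set in Fourier series, and we compare $L^2$ norms after summing over the gaps.

\section{Resonances and conformal distributions}

In this section we put the results of \cite{GHW} in the form used below. We write $\mathbb S^1=\rr\cup\{\infty\}$ for the boundary of the upper half-plane, and $\sigma=\Re s$.

\subsection{Conformal distributions}
Let $\Gamma\subset{\rm PSL}_2(\rr)$ be convex co-compact and let $\varrho:\Gamma\to{\rm O}(k)$ be a representation. The group acts on smooth $\cc^k$-valued $s$-densities on $\mathbb S^1$, in any M\"obius coordinate, by
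\[
T_\gamma\varphi=|\gamma'|^s\varrho(\gamma)^{-1}\,\varphi\circ\gamma ,\qquad T_\gamma T_{\gamma'}=T_{\gamma'\gamma}.
\]
If densities are trivialized by the round metric, $T_\gamma$ is a holomorphic family of operators on a fixed space.

To keep track of Jordan blocks we use the ring $R_j=\cc[\zeta]/(\zeta^j)$. We put $s=s_0+\zeta$ and replace each holomorphic function of $s$ by its Taylor polynomial. A distribution then means a continuous $R_j$-linear map $\omega:C^\infty(\mathbb S^1;R_j^k)\to R_j$. We set $\gamma_*\omega=\omega\circ T_\gamma$ and
\[
\mc D_j(\Gamma,\varrho,s_0):=\{\omega;\ {\rm supp}\,\omega\subset\Lambda_\Gamma,\ \gamma_*\omega=\omega\ \ \forall\gamma\in\Gamma\}.
\]
For $j=1$ and $\varrho=1$, a distribution satisfying $\gamma_*\omega=\omega$ for all $\gamma\in\Gamma$ is called \emph{conformal of dimension} $s_0$.

\begin{prop}[Guillarmou--Hilgert--Weich]\label{ghw}
Let $M=\Gamma\backslash\hh^2$ be convex co-compact and $s_0\notin\{\frac12,0,-\frac12,-1,\dots\}$. Let $(m_i)$ be the Jordan type of $s_0$, taken to be empty if $s_0$ is not a resonance. Then
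\begin{equation}\label{dim}
\dim_\cc\mc D_j(\Gamma,1,s_0)=\sum_i\min(j,m_i),\qquad j\geq1.
\end{equation}
If $0<\Re s_0<1$, the Jordan type of $X$ at $s_0-1$ is also $(m_i)$.
\end{prop}

This is \cite[Theorem 4.5]{GHW} together with its proof. There, the kernel of $(\Delta_M-s_0(1-s_0))^j$ on the range of the residue is identified with the corresponding space of first band Ruelle states. The latter is identified with the families $\omega^{(0)},\dots,\omega^{(j-1)}$ of distributions supported in $\Lambda_\Gamma$ that obey a transformation law, and this law says that $\sum(-\zeta)^i\omega^{(i)}\in\mc D_j(\Gamma,1,s_0)$. By \cite[Proposition 1.3]{GHW}, only the first band is present at $s_0-1$ when $0<\Re s_0<1$. Note that the numbers \eqref{dim} determine $(m_i)$.

\subsection{Finite covers}
Suppose that $\Gamma$ acts transitively on a finite set $Y$. Let $\varrho$ be the permutation representation and $\Gamma'$ the stabilizer of a point $y_0$. Then $\Lambda_{\Gamma'}=\Lambda_\Gamma$. An element of $\mc D_j(\Gamma,\varrho,s_0)$ is a family of scalar distributions $(\omega_y)_{y\in Y}$ with $\gamma_*\omega_y=\omega_{\gamma y}$, and it is determined by $\omega_{y_0}$, which can be any $\Gamma'$-invariant distribution supported in $\Lambda_\Gamma$. Hence
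\begin{equation}\label{cover}
\mc D_j(\Gamma',1,s_0)\simeq\mc D_j(\Gamma,\varrho,s_0).
\end{equation}

\subsection{Two integrals}
For $\xi\in\rr$, put $B_z(\xi)=\Gamma(z+i\xi)\Gamma(z-i\xi)/\Gamma(2z)$. Euler's beta integral and the reflection formula give
\begin{equation}\label{beta}
\int_\rr\frac{e^{i\xi u}\,du}{(2\cosh\frac u2)^{2z}}=B_z(\xi),\qquad
\int_\rr\frac{e^{i\xi u}\,du}{|2\sinh\frac u2|^{2z}}=\frac{\cosh\pi\xi}{\cos\pi z}\,B_z(\xi).
\end{equation}
The first formula holds for $\Re z>0$ and the second for $0<\Re z<1/2$. The second remains true for $\Re z>0$, $z\notin\frac12+\zz$, if $|2\sinh\frac u2|^{-2z}$ is defined as a distribution by analytic continuation. The same quotients of Gamma functions appear in the scattering matrix of a funnel \cite{GuZw}. We set $c(z):=B_z(0)/\cos\pi z$, which is holomorphic and non-zero in $0<\Re z<1/2$.

\section{Schottky groups with a short generator}\label{sec:schottky}

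In this section we reduce the computation of $\mc D_j$ to finite dimensional linear algebra, for a particular family of groups.

\subsection{The groups and their transfer operators}
Fix $q\geq1$ and let $a$ run over $\{\pm1,\dots,\pm q\}$. Fix disjoint closed intervals $I_a\subset(0,1)$ with centres $p_a$, and put $I=\bigcup I_a$. The parameters are $\ell\in(0,1]$, a small $\eps>0$, and real numbers $\tau_a=\tau_{-a}$ in a fixed bounded set. We define
\[
r_a^2=\eps e^{-\tau_a},\qquad \gamma_a(x)=p_a-\frac{r_a^2}{x-p_{-a}},\qquad h(x)=e^\ell x+\frac{e^\ell-1}{\ell}.
\]
We have $\gamma_{-a}=\gamma_a^{-1}$, and $\gamma_a$ maps the exterior of $U_{-a}$ onto the closure of $U_a:=(p_a-r_a,p_a+r_a)$. For small $\eps$, the closure of $U_a$ lies in the interior of $I_a$. The element $h$ is hyperbolic of length $\ell$, with fixed points $-1/\ell$ and $\infty$. It maps the complement of $U^-:=\{|x+1/\ell|<1/\ell\}$ onto the closure of $U^+:=\{|x+1/\ell|>e^\ell/\ell\}\cup\{\infty\}$. Since $h(0)>1$, the arcs $U^\pm,U_a$ have disjoint closures.

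Thus $h,\gamma_1,\dots,\gamma_q$ freely generate a non-elementary Schottky group $\Gamma$. The closed set $\mathbb S^1\setminus(U^+\cup U^-\cup\bigcup U_a)$ meets every $\Gamma$-orbit in $\mathbb S^1\setminus\Lambda_\Gamma$, and
\begin{equation}\label{limitset}
\Lambda_\Gamma=\{-1/\ell,\infty\}\sqcup\bigsqcup_{n\in\zz}h^n(\Lambda_\Gamma\cap I).
\end{equation}
Given symmetric orthogonal $k\times k$ matrices $J_a=J_{-a}$, we define $\varrho$ by $\varrho(h)=\Id$ and $\varrho(\gamma_a)=J_a$. For $\Re s>0$ and $y\in I$ we set
\begin{equation}\label{transfer}
\mc L_s\varphi(y):=\sum_a\sum_{n}g'(y)^sJ_a\,\varphi(g(y)),\qquad g=\gamma_ah^n .
\end{equation}
Here and below $n$ runs over $\zz$, except that $n=0$ is omitted when $y\in I_{-a}$. Each $g(y)$ lies in $U_a$. For fixed $\ell$, the derivative $g'$ decays exponentially in $|n|$, and each derivative of $\log g'$ is bounded uniformly in $n$. So $\mc L_s$ is a holomorphic family of bounded operators on $C^N(I;\cc^k)$ for every $N$.

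\begin{lemm}\label{restrict}
For $\Re s_0>0$, restriction to $I$ is an isomorphism from $\mc D_j(\Gamma,\varrho,s_0)$ onto the space of distributions $\nu$ supported in $I$ such that $\nu\circ\mc L_s=\nu$.
\end{lemm}

\begin{proof}
For $\nu$ supported in $I$, let $\nu_a$ be its part in $I_a$ and let $\Sigma\nu:=\sum_{n\in\zz}h^n_*\nu$. This series converges. Indeed, $h$ is a dilation in a M\"obius coordinate at each of its fixed points, so $T_{h^n}\varphi=\mc O(|n|^je^{-|n|\ell\Re s_0})$ in every $C^N(I)$. The equation $\nu\circ\mc L_s=\nu$ reads
\begin{equation}\label{system}
\nu_a={\gamma_a}_*(\Sigma\nu-\nu_{-a})\qquad\text{for all }a.
\end{equation}

Let $\omega\in\mc D_j$ and let $\nu$ be its restriction to $I$. By \eqref{limitset}, $\omega-\Sigma\nu$ is $h$-invariant and supported at the fixed points of $h$. On jets at these points, $T_h$ is triangular with diagonal entries $e^{\pm\ell(s+i)}$, $i=0,1,\dots$, so $1-T_h$ is invertible there. Hence $\omega=\Sigma\nu$, which proves injectivity. Since $\gamma_a$ maps $\Lambda_\Gamma\setminus U_{-a}$ onto $\Lambda_\Gamma\cap U_a$, the identity ${\gamma_a}_*\omega=\omega$ gives \eqref{system}.

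Conversely, assume \eqref{system} and put $\omega=\Sigma\nu$, which is $h$-invariant. The equation for $-a$ gives ${\gamma_a}_*\nu_{-a}=\omega-\nu_a$. Adding the equation for $a$, we get ${\gamma_a}_*\omega=\omega$. Moreover \eqref{system} shows that ${\rm supp}\,\nu_a\subset U_a$, so that ${\rm supp}\,\omega\subset U^+\cup U^-\cup\bigcup U_a$. By invariance, ${\rm supp}\,\omega\subset\Lambda_\Gamma$.
\end{proof}

\subsection{The sum over the short generator}
Let $S$ be a compact subset of $0<\Re s<1/2$. In the rest of this section, $C$ denotes constants which may depend on $S$, on the intervals, on $k$ and on the bound for $\tau$, but not on $\eps$, $\ell$ or $s\in S$. Let $\iota$ be the inclusion of $\cc^k$ as constant functions on $I$, and set
\[
\mu(s):=c(s)\,\ell^{2s-1},\qquad \beta_s\varphi:=\sum_ar_a^{2s}J_a\varphi(p_a),\qquad E_s:=\mc L_s-\mu(s)\,\iota\beta_s .
\]

\begin{lemm}\label{estimate}
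For $s\in S$ and $\ell\in(0,1]$ we have $\|E_s\|_{C^1\to C^1}\leq C\eps^\sigma$. If $\eps$ is small, independently of $\ell$, then $1-E_s$ is invertible on $C^N(I;\cc^k)$ for all $N\geq1$.
\end{lemm}

\begin{proof}
Fix $a$ and put
\[
u=\ell^{-1}\log(1+\ell y),\qquad v=\ell^{-1}\log(1+\ell p_{-a}),\qquad t=t_n=n+u-v.
\]
We have $u,v\in(0,1)$ and $\frac12\leq du/dy\leq1$. For all the terms of \eqref{transfer} it follows that $|t_n|\geq(1+|n|)/C$. Since $h^n(y)-p_{-a}=e^{\ell v}(e^{\ell t}-1)/\ell$, the map $g=\gamma_ah^n$ satisfies
\begin{equation}\label{gprime}
g'(y)=r_a^2e^{-\ell(u+v)}\Big(\frac2\ell\sinh\frac{\ell t}2\Big)^{-2},\qquad
g(y)-p_a=-\frac{r_a^2\,\ell\, e^{-\ell v}}{e^{\ell t}-1}.
\end{equation}
Let $k_s(t):=|\frac2\ell\sinh\frac{\ell t}2|^{-2s}$ and $b(t):=\ell+|t|^{-1}$. From \eqref{gprime} we get
\begin{equation}\label{pointwise}
|g'(y)^s|\leq C\eps^\sigma k_\sigma(t),\quad |g(y)-p_a|+g'(y)\leq C\eps\, b(t),\quad |(\log g')'(y)|\leq2b(t).
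\end{equation}
By \eqref{beta}, $\int_\rr k_s=\mu(s)$, and in particular $\ell\int_\rr k_\sigma\leq C\ell^{2\sigma}$. The function $k_\sigma$ decreases in $|t|$ and is at most $|t|^{-2\sigma}$. Therefore
\begin{equation}\label{summable}
\sum_nk_\sigma(t_n)b(t_n)+\int_{|t|\geq1}k_\sigma(t)b(t)\,dt\leq C.
\end{equation}

We now compare $\sum_nk_s(t_n)$ with $\int k_s$. The terms with $|n|\leq2$ and the corresponding part of the integral are bounded, because $2\sigma<1$. For the other terms we use $|k_s'|\leq Ck_\sigma b$ and \eqref{summable}. This gives $\sum_nk_s(t_n)=\mu(s)+\mc O(1)$. The factor $e^{-s\ell(u+v)}$ is $1+\mc O(\ell)$, and $\ell\mu(s)$ is bounded. The $y$-derivative of $\sum_n g'^{\,s}$ is controlled by \eqref{pointwise} and \eqref{summable}. We obtain
\begin{equation}\label{monopole}
\Big\|\sum_ng'^{\,s}-r_a^{2s}\mu(s)\Big\|_{C^1(I)}\leq C\eps^\sigma .
\end{equation}
Finally we write
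\[
E_s\varphi=\sum_aJ_a\Big[\sum_ng'^{\,s}\big(\varphi\circ g-\varphi(p_a)\big)+\Big(\sum_ng'^{\,s}-r_a^{2s}\mu(s)\Big)\varphi(p_a)\Big].
\]
By \eqref{pointwise} and \eqref{summable}, the first sum over $n$ has $C^1$ norm at most $C\eps^{\sigma+1}\|\varphi\|_{C^1}$. Together with \eqref{monopole}, this proves the first claim.

Take $\eps$ so small that $g'<1$, $\|E_s\|_{C^1\to C^1}\leq\frac12$ and $\sum_{a,n}g'^{\,\sigma+1}\leq\frac12$. The last bound is uniform in $\ell$ by \eqref{pointwise} and \eqref{summable}. In the $N$-th derivative of $E_s\varphi$, the terms containing $\varphi^{(N)}$ are $g'^{\,s+N}J_a\varphi^{(N)}\circ g$. Hence, for $N\geq2$,
\[
\|E_s\varphi\|_{C^N}\leq\tfrac12\|\varphi\|_{C^N}+C_{N,\eps,\ell}\|\varphi\|_{C^{N-1}}.
\]
By induction on $N$, the spectral radius of $E_s$ on $C^N$ is at most $\frac12$.
\end{proof}

\subsection{Reduction to a symmetric matrix}

\begin{prop}\label{reduction}
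For small $\eps$ and all $\ell\in(0,1]$, there is a $k\times k$ matrix $\Phi(s)$, holomorphic near $S$ and jointly continuous in $(s,\tau,\ell)$, with the following properties:\\
1) $\Phi(s)$ is symmetric and $\Phi(\bar s)=\overline{\Phi(s)}$;\\
2) $\big\|\Phi(s)-2\sum_{e=1}^qJ_ee^{-s\tau_e}\big\|\leq C(\eps^\sigma+\eps^{-\sigma}\ell^{1-2\sigma})$ for $s\in S$;\\
3) for $s_0\in S$ and $j\geq1$, $\mc D_j(\Gamma,\varrho,s_0)$ is isomorphic to the space of row vectors $v\in R_j^k$ such that $v\,\Phi(s_0+\zeta)=0$.
\end{prop}

\begin{proof}
We apply Lemma \ref{estimate} on a conjugation invariant compact neighbourhood of $S$ and set
\[
F(s):=\beta_s(1-E_s)^{-1}\iota,\qquad\Phi(s):=\eps^{-s}\big(F(s)-\mu(s)^{-1}\Id\big).
\]
The series $F=\sum_m\beta_sE_s^m\iota$ converges uniformly. Each term is continuous in $(s,\tau,\ell)$, because $E_s$ is strongly continuous on $C^1$ in these parameters. The identity $\Phi(\bar s)=\overline{\Phi(s)}$ is clear. Property 2) follows from $F=\beta_s\iota+\mc O(\eps^{2\sigma})$ and from $c(s)\neq0$.

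To prove 3), let $\nu$ be as in Lemma \ref{restrict}. It is continuous on $C^N$ for some $N\geq1$. As $1-E_s$ is invertible on $C^N$, the equation $\nu\mc L_s=\nu$ is equivalent to
\[
\nu=\mu\,v\,\beta_s(1-E_s)^{-1},\qquad v:=\nu\iota .
\]
So $\nu$ is determined by $v$, and composing with $\iota$ gives $v=\mu vF$. Conversely, if $v=\mu vF$, the displayed formula defines a distribution $\nu$ with $\nu\iota=v$, and hence $\nu\mc L_s=\nu$. Since $1-\mu F=-\mu\eps^s\Phi$, this proves 3).

It remains to show that $F$ is symmetric. Let $c_\gamma$ be the lower left entry of a matrix in ${\rm SL}_2(\rr)$ representing $\gamma$. We have $|c_{\gamma^{-1}}|=|c_\gamma|$, and $|c_{g\gamma_a}|^{-2}=r_a^2g'(p_a)$ because $\gamma_a(\infty)=p_a$. Iterating \eqref{transfer}, we find
\[
\beta_s\mc L_s^{m-1}\iota=\sum_\gamma|c_\gamma|^{-2s}\varrho(\gamma)^{-1},
\]
where $\gamma$ runs over the words $\gamma_{a_m}h^{n_{m-1}}\cdots\gamma_{a_2}h^{n_1}\gamma_{a_1}$ with $(n_i,a_{i+1})\neq(0,-a_i)$. This set of words is stable under inversion and $\varrho$ is orthogonal, so the sum is a symmetric matrix. Thus $\Theta(z):=z\beta_s(1-z\mc L_s)^{-1}\iota$ is symmetric for small $z\in\cc$. Let $F(s,z):=z\beta_s(1-zE_s)^{-1}\iota$. The resolvent identity gives $\Theta=F+\mu F\Theta$, so $F(s,z)=\Theta(1+\mu\Theta)^{-1}$ is symmetric for small $z$. It is holomorphic in $|z|<2$, and so it is symmetric at $z=1$.
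\end{proof}

\subsection{The dimension of the limit set}

\begin{lemm}\label{dimension}
Let $0<\delta_1<\delta\leq1/2$ and $\ell_+:=\eps^{\delta_1/(1-2\delta_1)}$. For small $\eps$ there is $\ell_-\in(0,\ell_+)$ such that, for all $\tau$, we have $\delta_\Gamma<\delta$ when $\ell=\ell_+$, and $\delta_\Gamma>\delta$ when $\ell=\ell_-$.
\end{lemm}

\begin{proof}
Take $\varrho=1$. The Patterson--Sullivan measure \cite{Pa} belongs to $\mc D_1(\Gamma,1,\delta_\Gamma)$. By Lemma \ref{restrict}, its restriction $\nu$ to $I$ is a non-zero positive measure with $\nu(\mc L_{\delta_\Gamma}1)=\nu(1)$. Since $g'<1$, the function $\mc L_s1$ decreases in $s>0$. Hence $\sup\mc L_s1<1$ implies $\delta_\Gamma<s$, and $\inf\mc L_s1>1$ implies $\delta_\Gamma>s$.

Fix $s\in(\delta_1,\delta)$. For $\ell=\ell_+$, \eqref{monopole} gives
\[
\mc L_s1\leq C\eps^s\ell_+^{2s-1}=C\eps^{(s-\delta_1)/(1-2\delta_1)},
\]
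which is less than $1$ for small $\eps$. For fixed $\eps$, \eqref{gprime} gives $\mc L_\delta1\geq C^{-1}\eps^\delta\sum_{1\leq n\leq1/\ell}n^{-2\delta}$. This tends to infinity as $\ell\to0$, because $2\delta\leq1$.
\end{proof}

\section{Prescribing resonances in the strip}

We can now choose the numbers $\tau_e$ and the matrices $J_e$.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{ghw}, it suffices to prove 1). Adding to $K$ and $Z$ a real point outside $K$, we may assume $Z\neq\emptyset$. Choose $\delta_1<\delta$ and a closed rectangle $S\subset\{0<\Re s<\delta_1\}$, symmetric about the real axis, whose interior contains $K$. Let $k$ be the largest length of the lists $\mathbf m(w)$ and $m$ their largest entry. We complete each list by zeros to $(m_1(w),\dots,m_k(w))$.

\textbf{The model matrix.} Let $z(s)=e^{-\eta s}$, with $\eta>0$ so small that $z$ is injective on $S$. We define
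\[
A(s):={\rm diag}(A_1(s),\dots,A_k(s)),\qquad A_i(s):=\prod_{w\in Z}\big(z(s)-z(w)\big)^{m_i(w)} .
\]
This is a polynomial in $z$ with real coefficients, of degree less than $L:=(m+1)\#Z$. By Rouch\'e's theorem there is $\eta_1>0$ with the following property: if $\tilde A$ is holomorphic near $S$ and $\|\tilde A-A\|\leq\eta_1$ on $S$, then $\det\tilde A$ and $\det A$ have the same number of zeros in $S$.

Let $\mc S$ be the finite set of symmetric signed permutation matrices of size $k$. It spans the real symmetric matrices. Indeed, the diagonal ones span the diagonal matrices, and averaging a transposition over the signs of its diagonal entries leaves only its two off-diagonal entries. Choose a basis $(H_i)$ of the symmetric matrices inside $\mc S$, and write
\[
A=\sum_{i}\sum_{0\leq n<L}\alpha_{i,n}H_iz^n,\qquad\alpha_{i,n}\in\rr .
\]

\textbf{The correction parameters.} Consider the symmetric matrix functions $B$, holomorphic near $S$, with $B(\bar s)=\overline{B(s)}$. Let ${\rm jet}(B)$ be the collection of the Taylor polynomials of degree $m$ of $B$ at the points of $Z$, and let $\mc J$ be the real vector space of all such jets. By Hermite interpolation in the variable $z$, the jets of the functions $H_iz^n$, $0\leq n<L$, form a basis of $\mc J$. So do the jets of $-sH_iz^n$, because $0\notin S$. For real parameters $x=(x_{i,n})$, we put
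\[
B_x(s):=\sum_{i,n}H_i\,z(s)^n\,(e^{-sx_{i,n}}-1),\qquad\Psi(x):={\rm jet}(B_x).
\]
Then $\Psi(0)=0$ and $d\Psi(0)$ is invertible. Choose a closed ball $\mc B$ centred at $0$ such that $\Psi$ is a homeomorphism of $\mc B$ onto a neighbourhood of $0$, and $\|B_x\|\leq\eta_1/2$ on $S$ for $x\in\mc B$. By Cauchy's estimates there is $\eta_2\in(0,\eta_1/2]$ such that
\begin{equation}\label{small}
\sup_S\|B\|\leq\eta_2\ \Longrightarrow\ -{\rm jet}(B)\in\Psi(\mc B).
\end{equation}
Finally, choose integers $Q\geq1$ and $N_{i,n}$ such that $\tilde A:=Q^{-1}\sum N_{i,n}H_iz^n$ satisfies $\|\tilde A-A\|\leq\eta_2/2$ on $S$.

\textbf{The surfaces.} For $x\in\mc B$, we let $(J_e,\tau_e)_{1\leq e\leq q}$ be the following list:
\begin{itemize}
\item for each $(i,n)$, $|N_{i,n}|$ copies of $({\rm sign}(N_{i,n})H_i,\ n\eta)$;
\item for each $(i,n)$, $Q$ copies of $(H_i,\ n\eta+x_{i,n})$ and $Q$ copies of $(-H_i,\ n\eta)$;
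\item one copy of $(J,0)$ for each $J\in\mc S$;
\item $Q'$ copies of $(\Id,0)$ and $Q'$ copies of $(-\Id,0)$.
\end{itemize}
Only the numbers $\tau_e$ depend on $x$. Let $|J|$ be the permutation matrix obtained by removing the signs of $J$. Since $\mc S=-\mc S$, we have
\begin{equation}\label{sums}
\sum_eJ_ee^{-s\tau_e}=Q(\tilde A+B_x),\qquad\sum_e|J_e|e^{-s\tau_e}=2Q'\Id+\mc O(1)
\end{equation}
on $S\times\mc B$, where $\mc O(1)$ does not depend on $Q'$. We fix $Q'$ so large that the second sum is invertible on $S\times\mc B$.

This fixes $q$. We choose the intervals $I_a$ and obtain groups $\Gamma=\Gamma(\eps,\ell,x)$ as in Section \ref{sec:schottky}. They carry two representations $\varrho_-$ and $\varrho_+$, given by the matrices $J_e$ and $|J_e|$. Through $\varrho_-$, the group $\Gamma$ acts on the set of the $2k$ vectors $\pm\mathbf e_1,\dots,\pm\mathbf e_k$. The action is transitive because all of $\mc S$ occurs in the list. The permutation representation splits into even and odd functions, that is, as $\varrho_+\oplus\varrho_-$.

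Let $\Gamma'$ be the stabilizer of $\mathbf e_1$ and $M:=\Gamma'\backslash\hh^2$. This surface is convex co-compact and $\delta_{\Gamma'}=\delta_\Gamma$. Let $\Phi_\pm$ be the matrices attached to $\varrho_\pm$ by Proposition \ref{reduction}. By \eqref{cover}, for $s_0\in S$,
\begin{equation}\label{splitting}
\dim\mc D_j(\Gamma',1,s_0)=\sum_\pm\dim\{v\in R_j^k;\ v\,\Phi_\pm(s_0+\zeta)=0\}.
\end{equation}

Let $\ell_\pm$ be as in Lemma \ref{dimension}. For $\ell\leq\ell_+$ and $s\in S$ we have
\[
\eps^{-\sigma}\ell^{1-2\sigma}\leq\eps^{(\delta_1-\sigma)/(1-2\delta_1)},
\]
which tends to $0$ uniformly as $\eps\to0$. By Proposition \ref{reduction} and \eqref{sums}, we can therefore fix $\eps$ so small that Lemma \ref{dimension} applies and that, for all $(x,\ell)\in\mc B\times[\ell_-,\ell_+]$, the matrix $\Phi_+$ is invertible on $S$ and
\begin{equation}\label{error}
\frac{\Phi_-}{2Q}=A+B_x+\mc E_{x,\ell},\qquad\sup_S\|\mc E_{x,\ell}\|\leq\eta_2 .
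\end{equation}

\textbf{The fixed point.} By 1) of Proposition \ref{reduction}, ${\rm jet}(\mc E_{x,\ell})$ belongs to $\mc J$, and it is continuous in $(x,\ell)$. The dimension $\delta_\Gamma$ is also continuous in $(x,\ell)$, by \cite{AnRo}. Let $\pi:\rr\to[\ell_-,\ell_+]$ be the nearest point projection. In view of \eqref{small},
\[
(x,\ell)\longmapsto\Big(\Psi^{-1}\big(-{\rm jet}(\mc E_{x,\ell})\big),\ \pi(\ell+\delta_\Gamma-\delta)\Big)
\]
is a continuous map of $\mc B\times[\ell_-,\ell_+]$ to itself. By Brouwer's theorem it has a fixed point $(x,\ell)$. Lemma \ref{dimension} excludes $\ell=\ell_\pm$, and so $\delta_\Gamma=\delta$. The first component gives ${\rm jet}(B_x+\mc E_{x,\ell})=0$.

Consider the surface $M$ for these parameters. At each $w\in Z$ we have $\Phi_-/2Q=A+\mc O((s-w)^{m+1})$. Since $A^{-1}$ has a pole of order at most $m$ there,
\[
\Phi_-(s)=2Q\big(\Id+\mc O(s-w)\big)A(s).
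\]
Thus the right hand side of \eqref{splitting} at $s_0=w$ equals $\sum_i\min(j,m_i(w))$ for every $j$. By Proposition \ref{ghw}, $w$ is a resonance of Jordan type $\mathbf m(w)$. Moreover, $\det\Phi_-$ and $\det A$ vanish to the same order at $w$. By \eqref{error} we have $\|\Phi_-/2Q-A\|\leq\eta_1$ on $S$, so the two determinants have the same number of zeros in $S$. Hence $\Phi_-$ is invertible on $S\setminus Z$, and \eqref{splitting} shows that $M$ has no resonance there.
\end{proof}

\section{Resonances in the left half-plane}

In this section $\Gamma$ is any non-elementary convex co-compact group, and $\Omega=\mathbb S^1\setminus\Lambda_\Gamma$. The components of $\Omega$ are called \emph{gaps}. The quotient $\Gamma\backslash\Omega$ is compact, and the stabilizer $\Gamma_J$ of a gap $J$ is generated by a hyperbolic element fixing the endpoints of $J$. For $y$ in a gap $J'$ and for a gap $J\neq J'$, we set
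\[
\theta(y):=\int_{\mathbb S^1\setminus J'}\frac{dz}{(y-z)^2},\qquad\theta_J(y):=\int_J\frac{dz}{(y-z)^2}.
\]
These are $1$-densities in $y$ which do not depend on the M\"obius coordinate. The density $\theta$ is $\Gamma$-invariant, and $\gamma\in\Gamma$ carries $\theta_J$ to $\theta_{\gamma J}$. The gaps are disjoint and infinitely many, so
\begin{equation}\label{gaps}
\sum_{J\not\ni y}\theta_J(y)\leq\theta(y),\qquad\theta_J(y)<\theta(y).
\end{equation}

We also need the intertwining operator $\mc K_s$ with kernel $|x-y|^{-2s}$, defined by analytic continuation from $\Re s<1/2$. Since $|\gamma x-\gamma y|^2=|\gamma'(x)\gamma'(y)||x-y|^2$, it maps conformal distributions of dimension $s$ to conformal distributions of dimension $1-s$. On the unit circle, it multiplies the $n$-th Fourier mode by
\[
2\sin(\pi s)\Gamma(1-2s)\frac{\Gamma(|n|+s)}{\Gamma(|n|+1-s)}.
\]
For $s\notin\frac12\zz$, the product $\mc K_{1-s}\mc K_s$ is thus a non-zero multiple of the identity.

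\begin{proof}[Proof of Theorem \ref{lens}]
Let $s$ be a resonance with $\sigma<0$. We have to show that $|\cos\pi s|>1$. By \cite[Proposition 4.3 and Section 5]{GHW}, negative integers and half-integers are not resonances, so $s\notin\frac12\zz$. Proposition \ref{ghw} gives a non-zero $\omega\in\mc D_1(\Gamma,1,s)$. Put $s'=1-s$.

\textbf{The boundary function.} On $\Omega$, the distribution $\mc K_s\omega$ is a smooth $\Gamma$-invariant $s$-density $f$. The function $G:=f\theta^{-s}$ is smooth and $\Gamma$-invariant on $\Omega$, hence bounded. In the round metric $\theta$ is bounded below, and $\sigma<0$, so $f$ is bounded. We extend $f$ by zero to $\mathbb S^1$. It is then a conformal distribution of dimension $s'$, and
\[
\mc K_s\omega-f\in\mc D_1(\Gamma,1,s').
\]
This space is zero by Proposition \ref{ghw}, because there is no resonance in $\Re s'>1$. Therefore $f=\mc K_s\omega$. In particular $G\not\equiv0$, and $\mc K_{s'}f$, which is a multiple of $\omega$, vanishes on $\Omega$.

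\textbf{The equation on one gap.} Fix a gap $J$ and a M\"obius coordinate in which $J=(0,\infty)$. Then $\Gamma_J$ is generated by a dilation $y\mapsto e^{\ell_J}y$. We have $\theta(y)=1/y$ for $y>0$ and $\theta_J(y)=1/|y|$ for $y<0$. Write $f(\pm e^v)=e^{-sv}G^J_\pm(v)$. The functions $G^J_\pm$ are $\ell_J$-periodic. They are bounded, since
\begin{equation}\label{Gpm}
G^J_+(v)=G(e^v),\qquad G^J_-(v)=G(y)\Big(\frac{\theta(y)}{\theta_J(y)}\Big)^s\ \text{ if }y=-e^v\in\Omega,
\end{equation}
and $G^J_-(v)=0$ if $-e^v\in\Lambda_\Gamma$. For $x=e^u$, the equation $\mc K_{s'}f(x)=0$ becomes, after multiplication by $x^{s'}$,
\[
\int_\rr\frac{G^J_+(v)\,dv}{|2\sinh\frac{u-v}2|^{2s'}}+\int_\rr\frac{G^J_-(v)\,dv}{(2\cosh\frac{u-v}2)^{2s'}}=0 .
\]
The singularity at $v=u$ is understood by analytic continuation in the exponent. This is compatible with the change of variable because $s'$ is not a pole. We take Fourier coefficients and use \eqref{beta}. As $B_{s'}(\xi)\neq0$ and $\cos\pi s'=-\cos\pi s$, we obtain
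\[
\cosh(\pi\xi)\,\widehat{G^J_+}(\xi)=\cos(\pi s)\,\widehat{G^J_-}(\xi),\qquad\xi\in\tfrac{2\pi}{\ell_J}\zz .
\]
By Parseval's identity, the $L^2$ norms over one period satisfy
\begin{equation}\label{onegap}
\|G^J_+\|^2\leq|\cos\pi s|^2\,\|G^J_-\|^2 .
\end{equation}

\textbf{The sum over the gaps.} Let $J$ run over a set of representatives of the finitely many $\Gamma$-orbits of gaps. By \eqref{Gpm},
\[
\sum_J\|G^J_+\|^2=\int_{\Gamma\backslash\Omega}|G|^2\,\theta\,dy>0.
\]
On the other hand, \eqref{Gpm}, \eqref{gaps} and $\sigma<0$ give
\[
\begin{split}
\sum_J\|G^J_-\|^2&=\sum_J\int_{\Gamma_J\backslash(\Omega\setminus J)}|G|^2\Big(\frac\theta{\theta_J}\Big)^{2\sigma}\theta_J\,dy
<\sum_J\int_{\Gamma_J\backslash(\Omega\setminus J)}|G|^2\,\theta_J\,dy\\
&=\int_{\Gamma\backslash\Omega}|G(y)|^2\sum_{J\not\ni y}\theta_J(y)\,dy\leq\int_{\Gamma\backslash\Omega}|G|^2\,\theta\,dy .
\end{split}
\]
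In the second line we have unfolded the integrals, and the sum is over all gaps not containing $y$. Thus $\sum_J\|G^J_-\|^2<\sum_J\|G^J_+\|^2$. Together with \eqref{onegap}, this forces $|\cos\pi s|>1$.
\end{proof}

\end{document}
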